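\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SD}{\mathcal{D}}
\newcommand{\SO}{\mathcal{O}}
\newcommand{\SM}{\mathcal{M}}
\newcommand{\SN}{\mathcal{N}}
\newcommand{\SE}{\mathcal{E}}
\newcommand{\SL}{\mathcal{L}}
\newcommand{\BDChol}{\mathbf{D}^{\mathrm b}_{\mathrm{hol}}}
\newcommand{\bfT}{\mathbf{T}}
\newcommand{\TC}{\mathbf{T}_{\CC}}
\newcommand{\rmE}{\mathrm{E}}
\newcommand{\rmR}{\mathrm{R}}
\newcommand{\Potimes}{\overset{+}{\otimes}}
\newcommand{\msupp}{\mathrm{SS}}
\newcommand{\SSE}{\mathrm{SS}^{\rmE}}
\newcommand{\CCyc}{\mathrm{CC}}
\newcommand{\CCE}{\mathrm{CC}^{\rmE}}
\newcommand{\CCirr}{\mathrm{CC}_{\mathrm{irr}}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\tl}[1]{\widetilde{#1}}
\renewcommand{\Re}{\operatorname{Re}}

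\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}
\newtheorem{example}[theorem]{\sc Example}

\title{On enhanced micro-supports and characteristic cycles\\
of irregular holonomic $\SD$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on a smooth complex projective variety the enhanced solution complexes of holonomic complexes of D-modules are exactly the enhanced ind-sheaves represented by an $\RR$-constructible enhanced sheaf whose micro-support is a complex algebraic Lagrangian subvariety of the cotangent bundle. The irregular Riemann-Hilbert correspondence thus becomes an equivalence with a category of ordinary sheaves modulo torsion, defined by one microlocal condition. Moreover, the characteristic cycle of the representing sheaf depends only on the D-module. This attaches to every holonomic D-module a canonical effective irregular characteristic cycle. It is homogeneous only in the regular case, and its conic limit is the usual characteristic cycle.
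\end{abstract}

\section{Introduction}

The target of the classical Riemann-Hilbert correspondence has a simple microlocal description. By Kashiwara-Schapira \cite[Theorem 8.5.5]{KS90}, an $\RR$-constructible complex of sheaves on a complex manifold $X$ is the solution complex of a regular holonomic complex of $\SD_X$-modules if and only if its micro-support is a complex Lagrangian subvariety of $T^*X$. The two objects then have the same characteristic cycle. For irregular holonomic D-modules, D'Agnolo and Kashiwara \cite{DK16} constructed a fully faithful functor $Sol_X^\rmE$ with values in enhanced ind-sheaves, and Kashiwara asked for its essential image. Mochizuki \cite{Moc22} described it by restriction to curves, while Ito \cite{Ito20} and Kuwagaki \cite{Kuw21} prescribed exponential normal forms after blow-ups. As far as we know, no counterpart of the microlocal criterion has been available.

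\medskip
In this paper we prove that the criterion remains true for all holonomic D-modules on projective varieties, once the Lagrangian subvarieties are allowed to be non-homogeneous. This also reveals the meaning of the irregular characteristic cycles of Takeuchi \cite{Tak22} and Kudomi-Takeuchi \cite{KT25}. In \cite{KT25} these cycles are defined for modules having a quasi-normal form and for exponential twists of regular modules. They live outside the polar divisor and depend in general on a choice of representatives of the exponential factors. We will see that every holonomic module has a canonical global cycle of this kind, which is the characteristic cycle of a sheaf.

\medskip
To state the results, let $X$ be a smooth complex projective variety and $(x,t;\xi,\tau)$ the coordinates of $T^*(X\times\RR)$. We denote by $\bfT(X)$ the category of $\RR$-constructible enhanced sheaves. Its objects are the bounded complexes of sheaves $F$ on $X\times\RR$ which are $\RR$-constructible up to $t=\pm\infty$ and satisfy $\CC_{\{t\geq0\}}\Potimes F\simeq F$. For such $F$ we set
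\begin{equation}
\SSE(F):=\{(x,\xi)\in T^*X\mid (x,t;\Re\xi,1)\in\msupp(F)\text{ for some }t\in\RR\}.
\end{equation}
Let $\TC(X)\subset\bfT(X)$ be the full subcategory of the objects for which $\SSE(F)$ is a complex algebraic Lagrangian subvariety of $T^*X$, possibly reducible or empty. For $c\geq0$ let $T_cF$ be the translate of $F$ by $c$ in the variable $t$. Following Tamarkin \cite{Tam18}, we call $F$ torsion if the natural morphism $F\to T_cF$ vanishes for some $c$.

\begin{theorem}\label{thm-main}
\begin{enumerate}
\item[\rm(i)] For any $\SM\in\BDChol(\SD_X)$ there exists $F\in\TC(X)$ such that
\begin{equation}\label{eq-model}
Sol_X^\rmE(\SM)\simeq\CC_X^\rmE\Potimes F.
\end{equation}
\item[\rm(ii)] For any $F\in\TC(X)$ there exists $\SM\in\BDChol(\SD_X)$ satisfying \eqref{eq-model}.
\end{enumerate}
Consequently there is an equivalence of triangulated categories
\begin{equation}
\BDChol(\SD_X)^{\mathrm{op}}\simeq\TC(X)/\{\text{torsion objects}\}.
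\end{equation}
\end{theorem}

We call an object $F\in\TC(X)$ satisfying \eqref{eq-model} a Lagrangian model of $\SM$. Its characteristic cycle induces an algebraic Lagrangian cycle $\CCE(F)$ in $T^*X$, supported in $\SSE(F)$. A module has many Lagrangian models, but they all give the same cycle.

\begin{theorem}\label{thm-cycle}
Let $\SM$ be a holonomic $\SD_X$-module and $F$ a Lagrangian model of it. Then $\CCirr(\SM):=\CCE(F)$ does not depend on $F$, and it has the following properties.
\begin{enumerate}
\item[\rm(i)] It is effective, and additive in exact sequences. On the smooth part of each of its components, the periods of the Liouville form $\xi\,dx$ are purely imaginary.
\item[\rm(ii)] We have $\CCyc(\SM)=\displaystyle\lim_{s\to+0}s\cdot\CCirr(\SM)$, where $s$ acts by dilation of the fibers.
\item[\rm(iii)] It is homogeneous if and only if $\SM$ is regular.
\end{enumerate}
\end{theorem}

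The assertion (ii) is a formula of the type of Ginsburg \cite{Gin86}. In contrast to \cite[Theorems 1.1 and 1.3]{KT25} it needs no correction term $d\log g$. We also show that $\CCirr$ commutes with the Fourier transform (Proposition \ref{prop-fourier}).

\medskip
The main point is Theorem \ref{thm-main} (i). The exponential factors of $\SM$ are only polar parts, so they prescribe the Lagrangian subvariety only at infinity. To find the subvariety itself, we multiply the exponential factors by a parameter $\lambda$, keep the Stokes data fixed, and let $\lambda\to+\infty$. An a priori estimate shows that the resulting equations have an algebraic semi-classical limit. The growth rates of their solutions then define a filtration of the solution sheaf, and the maximum principle forces it to split locally with pluriharmonic weights. The maximum principle is also the reason for Theorem \ref{thm-main} (ii) and for the uniqueness of the cycle (see Proposition \ref{prop-bars}).

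\medskip
Let us indicate the earlier work closest to ours. Kuwagaki \cite[Section 11]{Kuw21} conjectured that $\BDChol(\SD_X)$ is equivalent to a Fukaya category of $T^*X$, and he expected non-conic characteristic cycles as a consequence. A related conjecture is due to Kontsevich and Soibelman. Our theorems are a sheaf-theoretic counterpart of this prediction, in which all the Lagrangians are complex algebraic. On curves, Stokes data were described by Legendrian links in \cite{STWZ19}, and sheaves micro-supported on spectral curves were obtained from the exact WKB analysis in \cite{Kuw20}. The deformation by $\lambda$ is that of Mochizuki \cite[Section 4.5]{Moc11}. Our filtrations can be viewed as pluriharmonic maps to buildings in the sense of \cite{GS92}, and the idea of producing such maps as WKB limits comes from \cite{KNPS15}. Spectral curves with imaginary periods are known as Boutroux curves (see \cite{Ber11,EO24}). We use the curve test of \cite{Moc22} for Theorem \ref{thm-main}, and the open embedding theorem of Schmid-Vilonen \cite{SV96} for Theorem \ref{thm-cycle} (ii).

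\medskip
The paper proceeds as follows. Section \ref{sec-pre} fixes the notation and states the known results that we need. In Section \ref{sec-sheaf} we determine the generic structure of the objects of $\TC(X)$ and prove Theorem \ref{thm-main} (ii). In Section \ref{sec-exist} we construct Lagrangian models. Section \ref{sec-cycle} is devoted to Theorem \ref{thm-cycle}, and the appendix to a WKB estimate.

\section{Preliminary Notions and Results}\label{sec-pre}

Varieties are quasi-projective over $\CC$ and carry the classical topology. D-modules on them are algebraic. Recall that on a projective manifold every meromorphic connection is algebraic, by \cite{Mal96} and GAGA. The word subanalytic always means subanalytic in a compactification, where $\RR$ is compactified by $\overline\RR=\RR\sqcup\{\pm\infty\}$. We identify $T^*S$ with the real cotangent bundle of a smooth variety $S$ by $\xi\mapsto\Re\xi$. A curve in $S$ is a morphism $C\to S$ from a smooth connected algebraic curve, and its punctures are the points added in the smooth completion of $C$.

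\subsection{Enhanced Sheaves}

We define $\bfT(S)$ and $\TC(S)$ as in the introduction, constructibility being understood up to infinity. Let $\pi\colon S\times\RR\to S$ be the projection. For $F\in\bfT(S)$ we have $\msupp(F)\subset\{\tau\geq0\}$. The restriction $F|_x$ of $F$ to a line $\{x\}\times\RR$ is a finite direct sum of shifts of sheaves $\CC_{[a,b)}$ with $-\infty<a<b\leq+\infty$. These intervals are uniquely determined, and by a cylindrical cell decomposition adapted to $F$ they depend subanalytically on $x$. For a continuous function $w$ and $c>0$ we set
\begin{equation}
\rmE^w:=\CC_{\{t+w\geq0\}},\qquad \rmE^{w,c}:=\CC_{\{0\leq t+w<c\}}=\mathrm{Ker}(\rmE^w\to\rmE^{w-c}).
\end{equation}

\begin{theorem}[\cite{DK16}, \cite{Moc22}]\label{thm-known}
Let $X$ be a complex manifold.
\begin{enumerate}
\item[\rm(i)] The functor $Sol_X^\rmE$ is fully faithful on $\BDChol(\SD_X)$. It commutes with inverse images, tensor products and, up to a shift, proper direct images of good modules. It takes the localization along a hypersurface to the extension by zero from its complement. If $f$ is meromorphic and $\SN$ is regular holonomic, then
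$Sol_X^\rmE(\SE^f\otimes\SN)\simeq\CC_X^\rmE\Potimes(\rmE^{\Re f}\otimes\pi^{-1}Sol_X(\SN))$.
\item[\rm(ii)] If $X$ is compact and $F,G\in\bfT(X)$, then
\begin{equation}
\Hom(\CC_X^\rmE\Potimes F,\CC_X^\rmE\Potimes G)\simeq\varinjlim_{c\to+\infty}\Hom(F,T_cG).
\end{equation}
\item[\rm(iii)] {\rm(Curve test)} An $\RR$-constructible enhanced ind-sheaf on $X$ lies in the essential image of $Sol_X^\rmE$ if its inverse image by every holomorphic map from a disc $\Delta$ lies in that of $Sol_\Delta^\rmE$.
\end{enumerate}
\end{theorem}

By (ii), which is \cite[Proposition 4.7.9]{DK16}, the functor $\CC_X^\rmE\Potimes(\cdot)$ kills exactly the torsion objects. On any full triangulated subcategory stable by the translations, it induces a fully faithful functor from the quotient by the torsion objects.

\subsection{Enhanced Micro-supports}

For an $\RR$-constructible complex $F$ on $S\times\RR$ we set $\Gamma(F):=\msupp(F)\cap\{\tau=1\}\subset T^*S\times\RR$. Let $\rho\colon\Gamma(F)\to T^*S$ be the projection. Its image is $\SSE(F)$.

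\begin{lemma}\label{lem-leg}
The map $\rho$ is proper with finite fibers. Assume that $\SSE(F)$ is contained in a closed algebraic isotropic subset $\Lambda\subset T^*S$. Then $\SSE(F)$ is a union of Lagrangian components of $\Lambda$. Over the smooth part of $\Lambda$, the set $\Gamma(F)$ is locally a finite union of graphs of primitives of $-\Re(\xi\,dx)$.
\end{lemma}

\begin{proof}
The set $\msupp(F)$ is subanalytic and Lagrangian \cite[Theorem 8.4.2]{KS90}. So $dt+\Re(\xi\,dx)$ vanishes on every subanalytic arc in $\Gamma(F)$. If the image of such an arc in $T^*S$ is relatively compact, it has finite length, and $t$ is bounded on the arc. If the image is a point, $t$ is constant. The first assertion now follows from the curve selection lemma. In particular $\SSE(F)$ is closed and of pure real dimension $2\dim S$. Over the smooth part of a Lagrangian component of $\Lambda$, the set $\{\tau>0,\ (x,\xi/\tau)\in\Lambda\}$ is a coisotropic manifold. By the involutivity theorem and \cite[Proposition 6.5.2]{KS90}, $\msupp(F)$ is there a union of its bicharacteristic leaves. The leaves in $\{\tau=1\}$ are the graphs in question, which proves the other assertions.
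\end{proof}

Thus $F\in\bfT(S)$ belongs to $\TC(S)$ as soon as $\SSE(F)$ lies in an algebraic isotropic set. Hence $\TC(S)$ is triangulated and stable by the translations, and the last assertion of Theorem \ref{thm-main} follows from (i) and (ii).

\subsection{Norms and Stokes Structures}

A seminorm on a finite dimensional vector space $V$ will mean a function $v\colon V\to\RR\cup\{-\infty\}$ such that $v(0)=-\infty$, $v(as)=v(s)$ for $a\in\CC^*$, and $v(s+s')\leq\max\{v(s),v(s')\}$. It is a norm if $v^{-1}(-\infty)=0$. The sublevel sets of $v$ form a flag, so we can write
\begin{equation}\label{eq-norm}
v(s)=\max\{w_j\mid \ell_j(s)\neq0\}
\end{equation}
with linearly independent $\ell_j\in V^*$ and weights $w_j\in\RR$. We set $\deg v:=\sum_jw_j$. For any basis $(s_j)$ of $V/v^{-1}(-\infty)$ we have
\begin{equation}\label{eq-had}
\deg v\leq\sum_jv(s_j).
\end{equation}
Equality holds if and only if the basis splits $v$, that is, \eqref{eq-norm} holds for its dual basis. Any two norms are split by a common basis.

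\begin{definition}
A harmonic norm on a local system $\SL$ on a complex manifold $S$ is a family of norms $v_x$ on the stalks $\SL_x$ which is locally of the form \eqref{eq-norm}, for a flat basis $(\ell_j)$ of $\SL^*$ and weights $w_j=\Re\psi_j$ with $\psi_j$ holomorphic. If $S$ is a variety, we call it algebraic if the graphs of the $d\psi_j$ lie in an algebraic Lagrangian subvariety of $T^*S$ which is finite and \'etale over $S$. We denote by $F_v$ the quotient of $\pi^{-1}\SL$ by the subsheaf of the germs $s$ at $(x,t)$ such that $t+v_x(s)<0$.
\end{definition}

Locally on $S$ we have $F_v\simeq\bigoplus_j\rmE^{w_j}$. So if $v$ is algebraic and its weights form a subanalytic multi-valued function, then $F_v\in\TC(S)$.

Let $\SN$ be a meromorphic connection on a disc $\Delta$ with a pole at $z=0$, let $(m_k)$ be a frame of it, and let $\SL$ be its local system of solutions on $\Delta^*$. We use the Hukuhara-Turrittin theorem in the following form. After a ramification, which we always perform tacitly, there are $\varphi_i\in z^{-1}\CC[z^{-1}]$ and on each small sector a basis $(s_i)$ of $\SL$, such that the matrix $(e^{-\varphi_i}s_i(m_k))$ and its inverse have moderate growth. We call $(s_i)$ a Stokes basis. On the sector we define a norm by
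\begin{equation}
\mu\Bigl(\sum_ia_is_i\Bigr):=\max\{\Re\varphi_i\mid a_i\neq0\}.
\end{equation}
We say that a norm $v$ on $\SL$ is adapted to $\SN$ if $v-\mu$ is bounded near $0$, on sectors which cover all the directions. In that case $v$ determines the Stokes filtration, and hence the meromorphic structure of $\SN$. The following is the Riemann-Hilbert correspondence of Deligne and Malgrange in its enhanced form (see \cite[Section 9.8]{DK16}, \cite[Section 5]{DK18} and \cite{Moc22}).

\begin{proposition}\label{prop-dim1}
Let $v$ be a harmonic norm on $\SL$ over $\Delta^*$ and $j\colon\Delta^*\hookrightarrow\Delta$ the inclusion. Assume that the weights are real parts of functions meromorphic at $0$ after a ramification, and that every direction lies in a sector on which $v$ is split by a single flat basis. Then $\CC_\Delta^\rmE\Potimes j_!F_v\simeq Sol_\Delta^\rmE(\SN)$ for a meromorphic connection $\SN$ with solutions $\SL$, and $v$ is adapted to $\SN$.
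\end{proposition}

We also need the following classical fact.

\begin{lemma}\label{lem-rat}
A meromorphic function on a smooth connected variety $S$ is rational if it is rational on every curve in $S$ which is not contained in its polar set.
\end{lemma}

\begin{proof}
We may assume that $S$ is finite and \'etale over a Zariski open subset of $\CC^n$. The symmetric functions of the branches of our function are rational in each variable, and hence rational by the theorem of Hurwitz. So the function is algebraic. Being single-valued, it is rational.
\end{proof}

\section{Enhanced sheaves with a complex Lagrangian micro-support}\label{sec-sheaf}

In this section we prove Theorem \ref{thm-main} (ii). We first check that the objects of $\TC$ can be restricted to strata and extended by zero.

\begin{lemma}\label{lem-iso}
Let $Z\subset W$ be closed subvarieties of a smooth variety carrying a regular $2$-form $\Omega$, with $W$ irreducible. Assume that on a dense open subset of $W$ we have $\Omega=d\beta$, $\beta=\sum_ia_i\,d\log b_i$, where the $b_i$ are non-zero rational functions and the $a_i$ are regular functions on $W$ vanishing on $Z$. Then $\Omega$ vanishes on the smooth part of $Z$.
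\end{lemma}

\begin{proof}
We may assume $Z\neq W$. Take a resolution of $W$ on which the preimage of $Z$ is a divisor. At a general point of a component $E$ of this divisor, $a_i$ vanishes and $d\log b_i$ has at most a logarithmic pole. So $\beta$ is regular there and its pull-back to $E$ is zero. Hence that of $\Omega$ is zero. As each component of $Z$ is dominated by some $E$, the assertion follows.
\end{proof}

\begin{proposition}\label{prop-op}
Let $S$ be a smooth variety and $Y\subset S$ a smooth locally closed subvariety.
\begin{enumerate}
\item[\rm(i)] The restriction to $Y\times\RR$ maps $\TC(S)$ to $\TC(Y)$.
\item[\rm(ii)] If $Y$ is closed in the complement of a hypersurface $H\subset S$, the extension by zero maps $\TC(Y)$ to $\TC(S)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Both assertions are local for the Zariski topology.

(i) Take \'etale coordinates $(z,y)$ with $Y=\{z=0\}$ and dual coordinates $(\zeta,\eta)$. Let $F\in\TC(S)$. By \cite[Corollary 6.4.4]{KS90}, each point of $\SSE(F|_Y)$ is the limit of $(y,\eta)$ along a sequence of points $(z,y;\zeta,\eta)\in\SSE(F)$ such that $z\to0$ and $|z||\zeta|\to0$. For a component of $\SSE(F)$, let $W$ be the Zariski closure of its image by the map $(z,y;\zeta,\eta)\mapsto(z,y,\eta,(z_i\zeta_k)_{i,k})$. Let $Z\subset W$ be the locus where $z$ and all the coordinates $z_i\zeta_k$ vanish, regarded as a subvariety of $T^*Y$. The sets $Z$ cover $\SSE(F|_Y)$. On $W$ we have $d\eta\wedge dy=-d(\sum_i(z_i\zeta_i)\,d\log z_i)$, where we omit the $z_i$ which vanish identically. So $Z$ is isotropic by Lemma \ref{lem-iso}.

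(ii) The case of a closed embedding follows from \cite[Proposition 5.4.4]{KS90}. So let $Y=S\setminus H$ with $H=\{g=0\}$, and let $F$ be the extension by zero. Take $(x_0,t_0;\xi_0)\in\Gamma(F)$ with $x_0\in H$. Near $(x_0,t_0)$, the hypersurfaces $\{|g|=\delta\}$ are non-characteristic for $F$ for all small $\delta>0$, by the microlocal Bertini-Sard theorem. Moreover $F$ is the inductive limit of the $F_{\{|g|>\delta\}}$. By \cite[Proposition 5.4.8 and Exercise V.7]{KS90}, our point is therefore a limit of points
\begin{equation}
(x,t;\xi'),\qquad \xi'=\xi+s\,d\log g,\quad x\notin H,\quad (x,t;\xi)\in\Gamma(F),\quad s\in\RR.
\end{equation}
We can reach it along an arc of such points for which $(x,t;\xi')$ is analytic in a parameter $u\to+0$. On this arc $s\,d\log|g|=dt+\Re(\xi'dx)$. The right hand side is $O(1)\,du$, whereas $d\log|g|\sim k\,du/u$ with $k>0$. Hence $s\to0$.

Thus $(x_0,\xi_0)$ lies in $Z:=W\cap\{s=0\}$, where $W\subset T^*S\times\CC$ is the Zariski closure of the set of the points $(x,\xi+s\,d\log g,s)$ with $(x,\xi)\in\SSE(F|_Y)$ and $s\in\CC$. On each component of $W$ the symplectic form is equal to $d(s\,d\log g)$. So $Z$ is isotropic by Lemma \ref{lem-iso}.
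\end{proof}

By (i) and noetherian induction, for any $F\in\TC(X)$ there is a finite stratification of $X$ by smooth connected subvarieties $S$ such that each $\SSE(F|_S)$ is finite and \'etale over $S$. The next result describes $F$ on these strata. Although its conclusion is local, its proof is global.

\begin{proposition}\label{prop-bars}
Let $S$ be a smooth connected variety and $F\in\TC(S)$, and assume that $\Lambda=\SSE(F)$ is finite and \'etale over $S$. Then locally on $S$ the object $F$ is a finite direct sum of shifts of sheaves $\rmE^{\Re\psi}$ and $\rmE^{\Re\psi,c}$, where the $d\psi$ are branches of $\Lambda$ and the constants $c$ belong to a finite set independent of the point of $S$.
\end{proposition}

\begin{proof}
Fix $x_0\in S$. We work over neighborhoods $W$ of $x_0$, which we shrink freely. By Lemma \ref{lem-leg}, $\Gamma(F)$ is a finite union of leaves $\{t=-w_i,\ \xi=dw_i\}$ with $w_i$ pluriharmonic. As $\Lambda$ is \'etale, two of the $w_i$ having the same $1$-jet at $x_0$ are equal.

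\medskip\noindent
{\bf Step 1.} We show that $F$ lies in the triangulated category generated by the $\rmE^{w_i}$. We use induction on the number of leaves. If there is none, $F$ is constant in $t$ and hence zero. Otherwise choose $w=w_i$ with $w(x_0)$ minimal. Set $t_0=-w(x_0)$, $Z=\{t+w\geq0\}$ and $p=(x_0,t_0;dw(x_0),1)$. For any $b>t_0$, the complex $F$ is constant in $t$ on $W\times[b,+\infty)$ if $W$ is small. Therefore
\begin{equation}
\varinjlim_WH^k\rmR\Gamma_Z(W\times\RR;F)\simeq H^kV,\qquad V:=(\rmR\Gamma_ZF)_{(x_0,t_0)}.
\end{equation}
We thus obtain a morphism $V\otimes\rmE^w\to F$ whose cone $F'$ satisfies $(\rmR\Gamma_ZF')_{(x_0,t_0)}\simeq0$. Near $p$ the micro-support of $F'$ lies in the conormal bundle of $\partial Z$. By \cite[Proposition 6.6.1]{KS90}, $F'$ is microlocally isomorphic at $p$ to $V'\otimes\CC_Z$ for some complex $V'$, and the vanishing above gives $V'\simeq0$. So $p\notin\msupp(F')$, and $F'$ has fewer leaves than $F$.

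\medskip\noindent
{\bf Step 2.} For two of our functions $w,w'$ we have
\begin{equation}
\rmR\pi_*\rmR\mathcal{H}om(\rmE^w,\rmE^{w'})\simeq\rmR\Gamma_{\{w\geq w'\}}\CC_W.
\end{equation}
The stalk of this complex at $x_0$ is $\CC$ if $w=w'$ or $w(x_0)>w'(x_0)$. In all the other cases it is zero, because $\{w\geq w'\}$ is then, near $x_0$, either empty or a half-space with $x_0$ on its boundary. In particular there are no morphisms of non-zero degree. By Step 1 it follows that $F$ is isomorphic to a bounded complex $(F^\bullet,d^\bullet)$ of direct sums of the $\rmE^{w_i}$, whose differentials are constant matrices. After cancelling the entries which are isomorphisms, every non-zero entry $\rmE^w\to\rmE^{w'}$ satisfies $w>w'$ on $W$. We call the function $w-w'$ its length.

Assume that a non-zero entry of $d^q$ has minimal length at every point of $W$. Then the row and column operations needed to clear the other entries in its row and column are automorphisms of $F^q$ and $F^{q+1}$. As $d^2=0$, the entry then splits off as a direct summand $[\rmE^w\to\rmE^{w'}]$ of the complex (cf. \cite{Bar94}). Over a single point $x$ this procedure is always possible. It shows that the number of bounded intervals in $H^q(F|_x)$ is the rank of $d^q$, and that the shortest one has the length of the shortest entry at $x$.

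\medskip\noindent
{\bf Step 3.} The number of bounded intervals in $H^q(F|_x)$ is thus constant on $S$. Let $l_1(x)\leq l_2(x)\leq\cdots$ be their lengths. They are positive functions on the whole of $S$. Locally $l_1$ is a minimum of finitely many pluriharmonic functions. So $-l_1$ is plurisubharmonic and bounded above. It extends to a plurisubharmonic function on a smooth compactification of $S$, and hence $l_1$ is a constant $c$.

Take an entry whose length at $x_0$ is $c$. Its length is at least $c$ on $W$, so it is constant by the minimum principle. By Step 2 this entry splits off, and it gives a summand $\rmE^{w,c}[-q]$. As $x_0$ was arbitrary, $l_2$ is now everywhere locally the minimum of the lengths of the remaining entries. Repeating the argument for all the $l_k$ and all $q$, we obtain the assertion.
\end{proof}

\begin{proposition}\label{prop-conn}
Let $j\colon S\hookrightarrow Y$ be a smooth projective compactification with a normal crossing boundary $D$. Let $v$ be an algebraic harmonic norm with subanalytic weights on a local system $\SL$ on $S$. Then $\CC_Y^\rmE\Potimes j_!F_v\simeq Sol_Y^\rmE(\SM)$ for a meromorphic connection $\SM$ along $D$ with solutions $\SL$. Moreover $v$ is adapted to $\SM$ at the punctures of all the curves in $S$.
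\end{proposition}

\begin{proof}
Let $\gamma\colon\Delta\to Y$ be holomorphic with $\gamma(\Delta^*)\subset S$. We check the assumptions of Proposition \ref{prop-dim1} for $\gamma^*v$. After a ramification the forms $d\psi_j$ are meromorphic, so $\psi_j$ is the sum of a meromorphic function and $\kappa_j\log z$. The monodromy permutes the weights, hence $\kappa_j\in\RR$. The weights are subanalytic on rays, hence $\kappa_j=0$.

Consider a sufficiently thin and short sector around a given direction. Each non-zero difference $w_i-w_j$ either has no zero in it, or vanishes on a single arc issuing from the origin and changes sign across it. These arcs are pairwise equal or disjoint, and they cut the sector into chambers ordered by the argument. On a chamber the flag defined by $v$ is constant. So a basis which splits $v$ at one point of a chamber splits it on the closure of that chamber.

Suppose that $(s_j)$ splits $v$ with weights $w_j$ on all the chambers preceding some arc. Let $(s_j')$ be a splitting basis near a point $p$ of this arc. Then $s_j'=\sum_ig_{ij}s_i$, where $g_{ij}\neq0$ implies $w_i\leq w_j$ just before $p$. We define a new basis by
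\begin{equation}
s_j'':=\sum_{i\,:\,w_i(p)=w_j(p)}g_{ij}s_i.
\end{equation}
For the pairs $(i,j)$ in this sum, $w_i-w_j$ has not changed sign before $p$. So $v(s_j'')\leq w_j$ on all the preceding chambers. As $v_p(s_j''-s_j')<w_j(p)$, the same inequality holds near $p$. By \eqref{eq-had} the basis $(s_j'')$ splits $v$ on one more chamber. By induction we get a splitting on the whole sector.

Now let $\gamma\colon\Delta\to Y$ be any holomorphic map, and consider the inverse image of $\CC_Y^\rmE\Potimes j_!F_v$. It is zero if $\gamma(\Delta)\subset D$. Otherwise, outside the discrete set $\gamma^{-1}(D)$ the weights are locally bounded, so that it is the enhanced solution complex of a flat bundle. Proposition \ref{prop-dim1} provides the required meromorphic extension of this bundle across $\gamma^{-1}(D)$. Hence the curve test gives a holonomic complex $\SM$. By Theorem \ref{thm-known} (i) it is a flat bundle on $S$ and satisfies $\SM\simeq\SM(*D)$. The last assertion follows from Proposition \ref{prop-dim1} and the full faithfulness.
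\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main} (ii)]
The essential image of $Sol_X^\rmE$ is triangulated. So it suffices to treat the extension by zero of a cohomology sheaf $G=H^q(F|_S)$, where $S$ is a stratum as above. By Proposition \ref{prop-bars}, $\SL:=\pi_*G$ is a local system, and the image of $\pi^{-1}\SL\to G$ is locally the sum of the summands of type $\rmE^{\Re\psi}$. This image is $F_v$ for an algebraic harmonic norm $v$. Its weights are subanalytic, being the negatives of the end points of the unbounded intervals of $G|_x$.

The quotient $G/F_v$ is locally a sum of sheaves $\rmE^{w,c}$ with $c$ bounded. So its extension by zero is torsion, and we may replace $G$ by $F_v$. Choose a compactification $Y$ of $S$ as in Proposition \ref{prop-conn} such that $S\hookrightarrow X$ extends to a morphism $Y\to X$. The direct image of the connection given by that proposition is, up to a shift, the required holonomic complex.
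\end{proof}

\section{Harmonic norms on the solutions to irregular connections}\label{sec-exist}

We now turn to the construction of Lagrangian models. It rests on the following result.

\begin{theorem}\label{thm-norm}
Let $\SN$ be an irreducible algebraic integrable connection on a smooth connected variety $U$, and $\SL$ its local system of solutions. Then over some dense Zariski open subset $S\subset U$ there exists an algebraic harmonic norm on $\SL$ which is adapted to $\SN$ at the punctures of all the curves in $S$.
\end{theorem}

We may shrink $U$ freely. So we assume that it is affine of dimension $n\geq1$, with an \'etale map $(x_1,\ldots,x_n)\colon U\to\CC^n$. By Kedlaya \cite{Ked11} and Mochizuki \cite{Moc11}, there is a smooth projective compactification $Y$ of $U$ such that $\SN$ has a quasi-normal form along the normal crossing divisor $D=Y\setminus U$. The boundary of the real oriented blow-up of $Y$ along $D$ is covered by finitely many sectors. Each of them carries a basis $(s_i)$ of $\SL$ which splits the Stokes filtration, and the corresponding exponential factors $\varphi_i$.

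On an overlap, a vector with factor $\varphi$ involves a vector of the other basis with factor $\varphi'$ only if $\varphi'-\varphi$ is holomorphic or $\Re(\varphi'-\varphi)\to-\infty$. In the second case $\varphi'-\varphi$ is a monomial times a unit by goodness, and the condition is an open one on its argument. So after shrinking the sectors slightly, it is preserved under the multiplication by any element of
\begin{equation}
T:=\{\lambda\in\CC^*\mid|\arg\lambda|<\varepsilon\}\qquad(0<\varepsilon\ll1).
\end{equation}
Hence the same bases, with the factors $\lambda\varphi_i$, define a good Stokes structure along $D\times T$ on the pull-back of $\SL$ to $U\times T$. Every good Stokes structure comes from a good meromorphic connection (\cite{Moc11b}, \cite[Theorem 12.16]{Sab13}). We thus obtain a meromorphic connection $\tl\SN$ on $Y\times T$ with solutions $\SL$, such that for any local section $\sigma$ of $\tl\SN$ the functions
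\begin{equation}\label{eq-mod}
e^{-\lambda\varphi_i}s_i(\sigma)
\end{equation}
have moderate growth on the sectors, locally uniformly in $\lambda$. The exterior powers of $\tl\SN$ have the same property with respect to the exterior products of the $s_i$.

Let $H\subset Y$ be an ample divisor and $\mathcal{G}\neq0$ a torsion-free coherent sheaf on $Y\times T$. For $m\gg0$ the direct image of $\mathcal{G}(mH)$ on $T$ is coherent and non-zero. As $T$ is Stein, $\mathcal{G}(mH)$ then has a non-zero global section. We use this twice.

First, we apply it to the Deligne-Malgrange lattice of $\tl\SN$ (see \cite{Mal96}) and remove $H$ from $U$. From now on, a section means a global meromorphic section on $Y\times T$ which is holomorphic on $U\times T$. Thus $\tl\SN$ has a non-zero section.

Second, we apply it to ideals of denominators. It shows that every meromorphic function $a\neq0$ on $Y\times T$ is a quotient $P/Q$ of two elements of $H^0(Y;\SO(mH))\otimes\SO(T)$ for some $m$. Let $\lambda_\nu\to+\infty$ be a sequence of real numbers. We choose it so that none of the finitely many non-zero sections and functions used below vanishes identically on a slice $\{\lambda=\lambda_\nu\}$. We say that $a$ converges if $a(\cdot,\lambda_\nu)$ tends to a rational function, locally uniformly on a dense Zariski open subset of $Y$. Normalizing $P(\lambda_\nu)$ and $Q(\lambda_\nu)$ to unit vectors, we see that
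\begin{equation}\label{eq-dich}
\text{after passing to a subsequence, $a$ converges or $1/a$ converges to $0$.}
\end{equation}

Fix a Hermitian metric on the flat bundle of $\SL^*$ over $U$, independent of $\lambda$. It defines the pointwise norm $\|\sigma\|$ of a section. The following estimate is of Phragm\'en-Lindel\"of type. What matters is that its constants do not depend on $\lambda$.

\begin{lemma}\label{lem-PL}
Let $\sigma$ be a section of $\bigwedge^k\tl\SN$ and $z$ a coordinate at a puncture of a curve in $U$. Then there exist finitely many sectors covering all the directions, Stokes bases $(s_i)$ of $\bigwedge^k\SL$ on them with exponential factors $\varphi_i$, and constants $\delta,N,K>0$ such that
\begin{equation}
|s_i(\sigma)(z,\lambda)|\leq|z|^{-N}e^{\lambda(\Re\varphi_i(z)+K)}\sup_{\delta\leq|z'|\leq2\delta}\|\sigma(z',\lambda)\|
\end{equation}
for $0<|z|\leq\delta$ and all real $\lambda\geq1$.
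\end{lemma}

\begin{proof}
We pull back the bases above and replace the exponential factors by their polar parts. If the puncture is not mapped to $D$, we take any flat basis and $\varphi_i=0$. The graded pieces of the Stokes filtration are local systems on the punctured disc. For each of them choose a single-valued holomorphic frame, obtained from a flat basis by a matrix $z^\Theta$. On the $a$-th sector we lift these frames by the given splitting to a frame $(e_i^a)$, and we set
\begin{equation}
G^a(z,\lambda):=\bigl(e^{-\lambda\varphi_i}e_i^a(\sigma)\bigr)_i.
\end{equation}
By \eqref{eq-mod} this vector has moderate growth, locally uniformly in $\lambda$. On the overlaps we have $G^b=(1+R)G^a$. The entries of $R$ are products of functions of moderate growth, independent of $\lambda$, with exponentials $e^{\lambda(\varphi_j-\varphi_i)}$ for which $\Re(\varphi_j-\varphi_i)\to-\infty$. After shrinking the sectors and $T$, we thus have $|R|\leq K_0|z|^{-K_0}e^{-c|\lambda|/|z|}$ with $c>0$. Glue the $G^a$ to a smooth function $G$ by a partition of unity in $\arg z$. Then $\overline\partial G$ decays rapidly at $0$, locally uniformly in $\lambda$. Moreover, on a punctured disc independent of the real number $\lambda\geq1$, we have
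\begin{equation}\label{eq-dbar}
|G^a|\leq2|G|,\qquad|\overline\partial G|\leq|G|.
\end{equation}

The function $G$ differs from the Cauchy transform of $\overline\partial G$, which is bounded, by a function meromorphic at $0$. The polar coefficients of the latter are
\begin{equation}
\lim_{r\to0}\frac1{2\pi i}\int_{|z|=r}z^lG\,dz\qquad(l\geq0).
\end{equation}
By the Stokes formula they are holomorphic in $\lambda\in T$. For some $N_0$, those with $l\geq N_0$ vanish on an open subset of $T$, and hence on $T$. So $G_1:=z^{N_0}G$ is bounded for every $\lambda$.

Let $\eta$ be a cut-off function which is $1$ for $|z|\leq\delta$, vanishes for $|z|\geq2\delta$, and satisfies $|\overline\partial\eta|\leq2/\delta$. By the Cauchy-Pompeiu formula and \eqref{eq-dbar},
\begin{equation}
\sup|\eta G_1|\leq K_1\delta\sup|\overline\partial(\eta G_1)|\leq K_1\delta\sup|\eta G_1|+2K_1\sup_{\delta\leq|z|\leq2\delta}|G_1|
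\end{equation}
with an absolute constant $K_1$. For small $\delta$ the first term on the right is absorbed by the left hand side. On the annulus we have $|G_1|\leq e^{K_2\lambda}\|\sigma\|$. Returning from the $e_i^a$ to the $s_i$ costs only a fixed power of $|z|$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem-logder}
Let $\sigma$ be a section of $\bigwedge^k\tl\SN$, let $C$ be a curve in $U$ on which no $\sigma(\cdot,\lambda_\nu)$ vanishes identically, and let $B\subset C$ be a small disc. After passing to a subsequence, the following holds for all flat sections $s$ of $\bigwedge^k\SL$ on $B$ outside a hyperplane. The functions $f_\nu=s(\sigma)(\cdot,\lambda_\nu)$ are non-zero for large $\nu$, and $\lambda_\nu^{-1}f_\nu'/f_\nu$ is bounded in $L^1(B)$.
\end{lemma}

\begin{proof}
Let $C_0\subset C$ be the compact set obtained by removing the discs $\{|z|<\delta\}$ of Lemma \ref{lem-PL}. Let $m_\nu$ be the maximum of $\|\sigma(\cdot,\lambda_\nu)\|$ on $C_0$, attained at $p_\nu$. We work on the universal covering of $C$. We may assume that the points $p_\nu$ and the unit vectors $\sigma(p_\nu,\lambda_\nu)/m_\nu$ converge. Take any $s$ which does not annihilate the limit vector. By Lemma \ref{lem-PL}, the subharmonic functions $u_\nu=\lambda_\nu^{-1}\log(|f_\nu|/m_\nu)$ are locally uniformly bounded above. As $u_\nu(p_\nu)\to0$, they are bounded in $L^1_{\mathrm{loc}}$ by \cite[Theorem 4.1.9]{Hor83}. Their Laplacians are then positive measures of locally bounded mass. So their gradients are bounded in $L^1_{\mathrm{loc}}$.
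\end{proof}

We can now show that the family $\tl\SN$ has a semi-classical limit.

\begin{proposition}\label{prop-limit}
There is a non-empty column $\vec\sigma$ of sections of $\tl\SN$, linearly independent over the field of meromorphic functions, such that $\nabla\vec\sigma=\lambda A\vec\sigma$ in the directions of $U$, where the coefficients of the matrix of $1$-forms $A$ converge along a subsequence.
\end{proposition}

\begin{proof}
Take a section $\sigma\neq0$ and set $\theta_i=\lambda^{-1}\nabla_{\partial/\partial x_i}$. We first consider one operator $\theta=\theta_i$. Let $q=q_i$ be the largest integer for which $W_q:=\sigma\wedge\theta\sigma\wedge\cdots\wedge\theta^{q-1}\sigma$ is non-zero. Then
\begin{equation}\label{eq-ode}
\theta^q\sigma=a_1\theta^{q-1}\sigma+\cdots+a_q\sigma
\end{equation}
with meromorphic functions $a_j$ on $Y\times T$. We claim that they converge along a subsequence.

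Otherwise, by \eqref{eq-dich}, some $a_j(\cdot,\lambda_\nu)$ tends uniformly to infinity near a general point of $U$. Let $C$ be the integral curve of $\partial/\partial x_i$ through a very general point, and $B\subset C$ a small disc around this point. The curve $C$ is algebraic. We apply Lemma \ref{lem-logder} to the non-zero sections among the $\theta^lW_k$ with $k,l\leq q$. For general flat sections $s_1,\ldots,s_q$ of $\SL$ on $B$, the products $s_1\wedge\cdots\wedge s_k$ avoid the exceptional hyperplanes. Consider the Wronskians
\begin{equation}
h_k:=(s_1\wedge\cdots\wedge s_k)(W_k),\qquad h_0:=1.
\end{equation}
Each quotient $\theta^lh_k/h_k$ is either zero or a product of $l$ functions $\theta^{m+1}h_k/\theta^mh_k$, which are bounded in $L^1(B)$ along our sequence. So these quotients are bounded in measure. On the other hand, $s_1(\sigma),\ldots,s_q(\sigma)$ is a fundamental system of the equation \eqref{eq-ode} on $B$. The Frobenius factorization gives
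\begin{equation}
\theta^q-\sum_ja_j\theta^{q-j}=(\theta-b_q)\cdots(\theta-b_1),\qquad b_k=\frac{\theta h_k}{h_k}-\frac{\theta h_{k-1}}{h_{k-1}}.
\end{equation}
Hence $a_j$ is a universal polynomial in the $\theta^lh_k/h_k$, and it is bounded in measure on $B$. This contradiction proves the claim.

The convergent functions form a ring which is stable by the $\theta_i$. By \eqref{eq-ode} and the Leibniz rule, the module over this ring generated by the sections $\theta_1^{\alpha_1}\cdots\theta_n^{\alpha_n}\sigma$ $(0\leq\alpha_i<q_i)$ is stable by all the $\theta_i$. Consider the exterior products of the maximal linearly independent subfamilies of these generators. Their ratios are meromorphic functions. By \eqref{eq-dich} we can choose a subfamily $\vec\sigma$ such that all the other products are convergent multiples of its product. By Cramer's rule $\vec\sigma$ is a basis of our module, and the assertion follows.
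\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-norm}]
Choose a dense Zariski open subset $S\subset U$ on which $A(\cdot,\lambda_\nu)$ tends locally uniformly to a regular matrix $A_\infty$. The integrability condition $\lambda^{-1}dA=A\wedge A$ gives $A_\infty\wedge A_\infty=0$. Shrinking $S$, we assume that the joint eigenvalues of $A_\infty$ form a subvariety $\Lambda\subset T^*S$ which is finite and \'etale over $S$. It is Lagrangian by Lemma \ref{lem-wkb}.

\medskip\noindent
{\bf Step 1: the seminorm.} For a local section $s$ of $\SL$, the vector $y_\nu(s)=s(\vec\sigma)(\cdot,\lambda_\nu)$ solves $dy=\lambda_\nu A(\cdot,\lambda_\nu)y$. Fix a point $x_*\in S$ and a basis of $\SL_{x_*}$, and let $m_\nu>0$ be the maximum of $|y_\nu(s)(x_*)|$ over this basis. Taking limits along a fixed non-principal ultrafilter, we set
\begin{equation}
v_x(s):=\lim_\nu\frac1{\lambda_\nu}\log\frac{|y_\nu(s)(x)|}{m_\nu}\qquad(s\in\SL_x).
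\end{equation}
By the Gronwall inequality we have $\|\vec\sigma(\cdot,\lambda_\nu)\|\leq m_\nu e^{O(\lambda_\nu)}$ on compact subsets of $S$. So $v_x$ is a seminorm, and $v_{x_*}\not\equiv-\infty$. Moreover, at a puncture of a curve in $S$, Lemma \ref{lem-PL} yields a constant $K$ such that
\begin{equation}\label{eq-upper}
v\leq\mu+K.
\end{equation}

By Lemma \ref{lem-wkb}, on a small ball we have $v_x(s)=\max_i\{c_i(s)+\Re\psi_i(x)\}$. Here the $d\psi_i$ are the branches of $\Lambda$, and $c_i(s)$ is defined like $v(s)$ from the $i$-th component of $y_\nu(s)$ at the center of the ball. Each $c_i$ is a seminorm. Writing it in the form \eqref{eq-norm}, we obtain
\begin{equation}\label{eq-max}
v_x(s)=\max\{w_j(x)\mid j\in J,\ \ell_j(s)\neq0\}
\end{equation}
for a finite family $(\ell_j)_{j\in J}$ of flat linear forms, where each $w_j$ is one of the $\Re\psi_i$ plus a constant. The $\ell_j$ need not be linearly independent, and we do not yet know that they span $\SL^*$. Their common kernel $\SL_0=\{s\mid v(s)=-\infty\}$ is a local subsystem of some corank $k\geq1$.

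Call $I\subset J$ a base if $(\ell_j)_{j\in I}$ is a basis of $\SL_0^\perp$, and set $w_I=\sum_{j\in I}w_j$. Assume that the base $I$ maximizes $w_I(x)$. If $\ell_j$ with $j\in I$ occurs in the expansion of some $\ell_m$, then exchanging $j$ for $m$ gives another base, so that $w_j(x)\geq w_m(x)$. Therefore at the point $x$ we may replace $J$ by $I$ in \eqref{eq-max}. In particular
\begin{equation}\label{eq-deg}
\deg v=\max_Iw_I
\end{equation}
is a continuous plurisubharmonic function on $S$.

\medskip\noindent
{\bf Step 2: $v$ is a norm.} Let $e$ be a multi-valued flat generator of $\bigwedge^k\SL_0^\perp$, regarded as an analytic section of $\bigwedge^k\SN$. Consider a puncture of a curve in $S$, and expand $e=\sum_Pe_Ps_P^*$ in the exterior products of the dual of a Stokes basis. If $e_P\neq0$, then $(s_i)_{i\in P}$ is a basis of $\SL/\SL_0$. By \eqref{eq-had} and \eqref{eq-upper} we then have $\deg v\leq\sum_{i\in P}\Re\varphi_i+kK$. On the other hand, the coordinates of $s_P^*$ in a meromorphic frame are $\exp(-\sum_{i\in P}\varphi_i)$ times functions of moderate growth.

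Multiply $e$ by a power $z^\kappa$ to make it single-valued near the puncture. Let $f\not\equiv0$ be a linear combination with constant coefficients of its coordinates in this frame. For large $N$ the subharmonic function
\begin{equation}
\log|f|+\deg v+N\log|z|
\end{equation}
is bounded above near $z=0$. So its Riesz measure has finite mass near $0$. As $\deg v$ is subharmonic, $f$ has only finitely many zeros near $0$. Thus a non-constant ratio of two coordinates of $e$ takes each value only finitely many times near $0$. By Picard's theorem it is meromorphic at $0$.

By Lemma \ref{lem-rat}, the ratios of the coordinates of $e$ in a rational frame of $\bigwedge^k\SN$ are rational functions on $S$. This means that the flat subbundle $\SO\otimes\SL_0^\perp$ of $\SN$ is algebraic. Since $\SN$ is irreducible and $k\geq1$, we get $\SL_0=0$.

\medskip\noindent
{\bf Step 3: $v$ is harmonic and adapted.} Let $C$ be a curve in $S$. At each puncture, $\deg\mu=\Re\sum_i\varphi_i$ is the real part of an unramified polar part. By the classical existence theorem on compact Riemann surfaces, there is a harmonic function $h$ on $C$ such that $h-\deg\mu$ is bounded at every puncture. The function $\deg v-h$ is subharmonic on $C$, and bounded above by \eqref{eq-upper}. Hence it is constant. In particular $\deg v-\deg\mu$ is bounded. Comparing $v$ and $\mu$ in a common splitting basis and using \eqref{eq-upper} again, we find that $v-\mu$ is bounded.

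Finally, fix $x_0\in S$ and a base $I$ with $w_I(x_0)=\deg v_{x_0}$. The function $w_I-\deg v$ is non-positive near $x_0$ and vanishes at $x_0$. We have just seen that it is harmonic on every curve. Considering the lines through $x_0$ in the \'etale coordinates, we conclude that it vanishes on a ball. So on this whole ball \eqref{eq-max} holds with $J$ replaced by $I$. Hence $v$ is an algebraic harmonic norm.
\end{proof}

\begin{corollary}\label{cor-model}
In the situation of Theorem \ref{thm-norm}, let $j\colon S\hookrightarrow Y'$ be a smooth projective compactification with a normal crossing boundary. Then $F_v\in\TC(S)$ and $Sol_{Y'}^\rmE(j_*(\SN|_S))\simeq\CC_{Y'}^\rmE\Potimes j_!F_v$.
\end{corollary}

\begin{proof}
Near a boundary point and after a ramification, the $d\psi_j$ are closed meromorphic $1$-forms with poles on the boundary $\{z_1\cdots z_l=0\}$. So $\psi_j$ is the sum of a meromorphic function and $\sum_m\kappa_m\log z_m$. The $\kappa_m$ are real, because the monodromy permutes the weights. On a curve transversal to $\{z_m=0\}$, the weights are at a bounded distance from the real parts of the exponential factors. This forces $\kappa_m=0$. Hence the weights are subanalytic, and Proposition \ref{prop-conn} gives a meromorphic connection $\SM$ with solutions $\SL$. As $v$ is adapted to both $\SM$ and $\SN$, the analytic isomorphism between them is rational on every curve in $S$. It is algebraic by Lemma \ref{lem-rat}.
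\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main} (i)]
By Theorem \ref{thm-known} (ii), the complexes which have a Lagrangian model form a triangulated subcategory of $\BDChol(\SD_X)$. We argue by induction on the dimension of the support, and may assume that $\SM$ is a simple module with support $Z$. The case where $Z$ is a point is clear.

Otherwise choose a hypersurface $H\not\supset Z$ such that $S=Z\setminus H$ is smooth and $\SM|_{X\setminus H}$ is the direct image of an irreducible connection $\SN$ on $S$. Enlarging $H$, we may assume that the norm $v$ of Theorem \ref{thm-norm} exists on $S$. Apply Corollary \ref{cor-model} to a compactification of $S$ which maps to $X$, and take the direct image. We see that $Sol_X^\rmE(\SM(*H))$ is represented by the extension by zero of $F_v[-\operatorname{codim}Z]$. This object lies in $\TC(X)$ by Proposition \ref{prop-op} (ii). The cone of $\SM\to\SM(*H)$ is supported in $Z\cap H$, so the induction hypothesis applies to it. Hence $\SM$ has a Lagrangian model.
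\end{proof}

\section{Canonical irregular characteristic cycles}\label{sec-cycle}

Let $\alpha$ be a subanalytically constructible function on $S\times\RR$. The part of its characteristic cycle \cite[Chapter IX]{KS90} in $\{\tau>0\}$ is the cone over a cycle in $T^*S\times\RR$. By Lemma \ref{lem-leg} we can push this cycle forward to $T^*S$. We denote the result by $\CCE(\alpha)$, and we set $\CCE(F):=\CCE(\chi(F))$. The map $\CCE$ is additive and invariant under the translations in $t$.

We fix the orientations so that $\CCE(\rmE^0)$ is the zero section with its complex orientation. For a complex constructible $G$ and a holomorphic function $\psi$, the change of variable $t\mapsto t+\Re\psi$ then gives
\begin{equation}\label{eq-twist}
\CCE(\rmE^{\Re\psi}\otimes\pi^{-1}G)=\CCyc(G)+d\psi.
\end{equation}
Here we use the convention of \cite{KT25}, for which $\CCyc(Sol_X(\SM))=\CCyc(\SM)$. If $F\in\TC(S)$, then $\CCE(F)$ is a cycle of top dimension in $\SSE(F)$, and hence an algebraic Lagrangian cycle.

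\begin{proposition}\label{prop-tors}
If $F\in\TC(X)$ is torsion, then $\CCE(F)=0$.
\end{proposition}

\begin{proof}
All the intervals of all the $F|_x$ are bounded. By Proposition \ref{prop-bars}, applied on finitely many strata, their lengths belong to a finite set. For $c$ in this set, define $\alpha_c(x,\cdot)$ to be the sum of the functions $(-1)^q\mathbf{1}_{[a,+\infty)}$ over the summands $\CC_{[a,a+c)}[-q]$ of $F|_x$. Then $\alpha_c$ is constructible, and $\chi(F)=\sum_c(\alpha_c-T_c\alpha_c)$. The assertion follows from the translation invariance of $\CCE$.
\end{proof}

If $F$ and $F'$ are Lagrangian models of $\SM$, Theorem \ref{thm-known} (ii) gives a morphism $F\to T_cF'$ whose cone is a torsion object of $\TC(X)$. So $\CCE(F)=\CCE(F')$, and the following definition makes sense.

\begin{definition}
For $\SM\in\BDChol(\SD_X)$ with a Lagrangian model $F$, we call $\CCirr(\SM):=\CCE(F)$ the irregular characteristic cycle of $\SM$.
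\end{definition}

In the same way, distinguished triangles lift to Lagrangian models, so $\CCirr$ is additive. If $H$ is a hypersurface, then $F_{(X\setminus H)\times\RR}$ is a Lagrangian model of $\SM(*H)$ by Proposition \ref{prop-op}. So the part of $\CCirr(\SM)$ over $X\setminus H$ depends only on the algebraic restriction of $\SM$ to $X\setminus H$. In particular $\CCirr$ is defined for holonomic modules on affine spaces. If $\SM$ is regular, $\rmE^0\otimes\pi^{-1}Sol_X(\SM)$ is a Lagrangian model, and $\CCirr(\SM)=\CCyc(\SM)$ by \eqref{eq-twist}.

\begin{proposition}\label{prop-gins}
For any $\SM\in\BDChol(\SD_X)$ we have $\CCyc(\SM)=\lim_{s\to+0}s\cdot\CCirr(\SM)$.
\end{proposition}

\begin{proof}
Let $F$ be a Lagrangian model. Extend it to a complex $\overline F$ on $X\times\overline\RR$, by the full direct image at $t=+\infty$ and by zero at $t=-\infty$. Let $\overline\pi\colon X\times\overline\RR\to X$ be the projection. The complex $Sol_X(\SM)$ is the sheafification of $\CC_X^\rmE\Potimes F$, that is, the inductive limit of $\rmR\pi_*\rmR\Gamma_{\{t\geq-a\}}F$ for $a\to+\infty$ (see \cite[Section 3]{DK21}). Hence
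\begin{equation}
Sol_X(\SM)\simeq\rmR\overline\pi_*\overline F.
\end{equation}

We use the open embedding theorem \cite[Theorem 4.2]{SV96}, with the signs of \cite{KS90}. If the boundary of an open set is defined by a $C^1$ function $f$ which is positive inside, it states that the characteristic cycles of the direct image and of the extension by zero of a constructible complex $G$ are the limits of $\CCyc(G)+s\,d\log f$ and $\CCyc(G)-s\,d\log f$ respectively, as $s\to+0$. It holds in any analytic-geometric category. So we may take $f=e^{-t}$ at $+\infty$ and $f=e^t$ at $-\infty$, which gives at both ends
\begin{equation}
\CCyc(\overline F)=\lim_{s\to+0}\bigl(\CCyc(F)-s\,dt\bigr).
\end{equation}
By Lemma \ref{lem-leg}, for $s>0$ the cycle $\CCyc(F)-s\,dt$ has no accumulation point over $t=\pm\infty$. Its direct image by $\overline\pi$ is obtained by intersecting $\CCyc(F)$ with $\{\tau=s\}$ and projecting to $T^*X$, so it is $s\cdot\CCE(F)$. The orientations agree, as we see for $F=\rmE^0$. Proper direct images commute with characteristic cycles \cite[Proposition 9.4.2]{KS90} and with limits of cycles \cite[Proposition 2.8]{FKT26}. This proves the formula.
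\end{proof}

To prove the effectivity we use the Fourier transform. Let $V=\CC^d$. For a holonomic $\SD_V$-module $\SM$, let $\SM^\wedge$ be its transform with the kernel $e^{-\langle x,y\rangle}$, and define $\Phi\colon T^*V\to T^*V^*$ by $\Phi(x,\xi)=(\xi,-x)$.

\begin{proposition}\label{prop-fourier}
We have $\CCirr(\SM^\wedge)=\Phi_*\CCirr(\SM)$.
\end{proposition}

\begin{proof}
Let $F\in\TC(V)$ be the restriction of a Lagrangian model on $\PP^d$. By Kashiwara-Schapira \cite{KS16}, the enhanced solution complex of $\SM^\wedge$ is represented, up to infinity, by the enhanced Fourier-Sato transform $F^\wedge\in\bfT(V^*)$. Its stalks are
\begin{equation}
F^\wedge_{(y,t)}\simeq\rmR\Gamma_c\bigl(\{(x,t')\mid\Re\langle x,y\rangle+t'\leq t\};F\bigr)[d].
\end{equation}
We reduce to the conic transform as in \cite{DAg14}. Let $G$ be the conic complex on $V\times\RR^2$ which is the pull-back of $F$ by $(x,t',u)\mapsto(x/u,t'/u)$ for $u>0$, and is zero for $u\leq0$. Up to a shift depending only on $d$, the complex $F^\wedge$ is the restriction of the Fourier-Sato transform of $G$ to the affine hyperplane of the points $(y,1,-t)$. This hyperplane is transversal to the rays.

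The Fourier-Sato transform preserves micro-supports, and characteristic cycles up to a universal sign, under the identification $(e;e^*)\mapsto(e^*;-e)$ of the cotangent bundles \cite[Theorem 5.5.5 and Exercise IX.7]{KS90}. Taking $e=(x,t',1)$ and $e^*=(\xi,1,-t)$, we obtain $\SSE(F^\wedge)=\Phi(\SSE(F))$ and $\CCE(F^\wedge)=\pm\Phi_*\CCE(F)$, with a sign depending only on $d$. By Proposition \ref{prop-op} (ii), the extension of $F^\wedge$ by zero is a Lagrangian model. The sign is $+$, as we see by taking for $\SM$ the delta module at the origin.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-cycle}]
We have already proved the independence of $F$, the additivity and (ii). By Lemma \ref{lem-leg}, the form $\Re(\xi\,dx)$ becomes exact on a finite covering of a dense Zariski open subset of each component. Hence its periods on the smooth part of the component vanish.

Let $\Lambda$ be a component of $\CCirr(\SM)$ and $m$ its multiplicity. Assume first that $\Lambda$ dominates $X$, and apply Proposition \ref{prop-bars} on a dense open set where $\SM$ is a connection. The summands $\rmE^{w,c}$ contribute nothing to the cycle. The summands $\rmE^w$ all lie in degree $0$, because the stalks of $F$ for $t\gg0$ are those of $Sol_X(\SM)$. So $m\geq0$.

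In general we embed $X$ in $\PP^d$. The direct image replaces each component by its preimage in $T^*\PP^d|_X$. It preserves the multiplicities up to a universal sign, which is $+$ by the case $\SM=\SO_X$. We may thus assume that $\SM$ is a module on $V=\CC^d$. Tensoring with $\SE^q$, for a quadratic form $q$, translates the cycle by $dq$. For general $q$, the map $(x,\xi)\mapsto\xi+dq(x)$ is \'etale at a given smooth point of $\Lambda$. Then $\Phi(\Lambda+dq)$ dominates $V^*$. By Proposition \ref{prop-fourier} it has multiplicity $m$ in the cycle of the holonomic module $(\SM\otimes\SE^q)^\wedge$. Hence $m\geq0$, which completes the proof of (i).

We know that $\CCirr(\SM)$ is homogeneous for regular $\SM$. Conversely, assume that it is homogeneous. By (i) the same holds for the composition factors of $\SM$, so we may assume that $\SM$ is simple. Let $S$, $H$, $\SN$ and $v$ be as in the proof of Theorem \ref{thm-main} (i). Over $X\setminus H$ the cycle is locally the sum of the preimages in $T^*X|_S$ of the graphs of the $d\psi_j$. So $d\psi_j=0$ for all $j$, and the weights of $v$ are constant. As $v$ is adapted to $\SN$, all the exponential factors of $\SN$ on all the curves vanish. Therefore $\SN$ is regular, and so is its minimal extension $\SM$.
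\end{proof}

\begin{example}
(i) Let $\SM=\SE^f\otimes\SN$, where $\SN$ is regular holonomic and $f$ is meromorphic along a hypersurface $H$. The extension by zero of $\rmE^{\Re f}\otimes\pi^{-1}Sol_X(\SN)$ is a Lagrangian model. By \eqref{eq-twist}, over $X\setminus H$ we have $\CCirr(\SM)=\CCyc(\SN)+df$. This is the cycle of \cite[Theorem 1.3]{KT25}.

\medskip\noindent
(ii) Let $\SM$ be the module on $\CC$ defined by $u''=(x^3+ax+b)u$. By Theorem \ref{thm-cycle} (i) and (ii), $\CCirr(\SM)$ is the divisor of a polynomial in $(x,\xi)$ which is monic of degree two in $\xi$. The module is irreducible, and its exponential factors at infinity are $\pm(\frac25x^{5/2}+ax^{1/2})$. Since its harmonic norm is adapted, the two branches of the cycle are $\xi=\pm(x^{3/2}+\frac a2x^{-1/2})+O(x^{-3/2})$. Hence
\begin{equation}
\CCirr(\SM)=\bigl[\{\xi^2=x^3+ax+c\}\bigr]
\end{equation}
for some $c\in\CC$. All the periods of $\xi\,dx$ on this curve are purely imaginary, so in general $c\neq b$. For instance, if $a=0$ and $c\neq0$, the group of periods is non-zero and stable by the cubic roots of unity, which is impossible. So for $a=0$ the cycle is the cusp $\{\xi^2=x^3\}$, whatever the value of $b$.
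\end{example}

\begin{remark}
The projectivity of $X$ enters through the existence of global sections and through the maximum principle. We make no claim for general complex manifolds. Note also that $\SSE(F)$ contains the support of $\CCirr(\SM)$ for every Lagrangian model $F$, but it can be larger, since we may add torsion objects to $F$.
\end{remark}

\appendix
\section{A supplement to the proof of Theorem \ref{thm-norm}}

The following WKB estimate is standard for simple eigenvalues (cf. \cite{KNPS15}). We include a proof, because we allow multiple eigenvalues and have no information on the speed of convergence.

\begin{lemma}\label{lem-wkb}
Let $dy=\lambda_\nu A_\nu y$ be integrable holomorphic systems near $0\in\CC^n$, where $\lambda_\nu\to+\infty$ and $A_\nu\to A_\infty$ uniformly. Assume that the joint eigenvalues of $A_\infty$ are holomorphic $1$-forms $\omega_1,\ldots,\omega_m$ which are pairwise distinct at $0$. Then $\omega_i=d\psi_i$ with $\psi_i(0)=0$. Moreover, there are a ball $B$ around $0$ and, for large $\nu$, a decomposition $\bigoplus_iV_{i,\nu}$ of the space of solutions, such that for each $x\in B$ we have
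\begin{equation}
\log|y(x)|=\max_i\bigl\{\log|y^{(i)}(0)|+\lambda_\nu\Re\psi_i(x)\bigr\}+o(\lambda_\nu)
\end{equation}
uniformly in the non-zero solution $y=\sum_iy^{(i)}$, $y^{(i)}\in V_{i,\nu}$.
\end{lemma}

\begin{proof}
A holomorphic change of frame independent of $\nu$ conjugates $A_\nu$ up to an error $O(1/\lambda_\nu)$. So we may assume that the generalized eigenspaces $E_i$ of $A_\infty$ are constant. On $E_i$ we have $A_\infty=\omega_i+N_i$, where at each point the components of $N_i$ are commuting nilpotent matrices. Given a point and $\eta>0$, we can therefore find a constant Hermitian norm for which the $E_i$ are orthogonal and $|N_i|\leq\eta$ near that point.

Choose a vector $e$ and the numbering so that $\Re\omega_1(e)<\cdots<\Re\omega_m(e)$ at $0$. Take such a norm at $0$, with $\eta$ much smaller than the gaps. Set $x_\pm=\pm\varepsilon e$ for a small $\varepsilon>0$. Let $B$ be so small that for $x\in B$ the segments from $x_-$ to $x$ and from $x$ to $x_+$ have directions close to $e$. For a solution $y$, let $r$ be the ratio of the norms of its projections to $E_{<i}$ and $E_{\geq i}$. Along these segments we have
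\begin{equation}
r'\leq\lambda_\nu\bigl(-c\,r+o(1)(1+r)^2\bigr)
\end{equation}
with a constant $c>0$. Hence $y(x_-)\in E_{\geq i}$ implies that $r=o(1)$ uniformly on $B$. In the same way, going backwards, $y(x_+)\in E_{\leq i}$ implies that the angle between $y(x)$ and $E_{\leq i}$ is $o(1)$. Set
\begin{equation}
V_{i,\nu}:=\{y\mid y(x_-)\in E_{\geq i},\ y(x_+)\in E_{\leq i}\}.
\end{equation}
This space has dimension at least $\dim E_i$, and on $B$ its elements make an angle $o(1)$ with $E_i$. So for large $\nu$ the $V_{i,\nu}$ form a direct sum decomposition of the space of solutions, and $|y(x)|$ is uniformly comparable to $\max_i|y^{(i)}(x)|$.

For $y\in V_{i,\nu}$, the projection $u$ of $y$ to $E_i$ satisfies $du=\lambda_\nu((\omega_i+N_i)u+o(|u|))$ on $B$. Let $\gamma$ be a path in $B$ from $0$ to $x$. For any $\eta>0$ we can cut it into finitely many pieces, on each of which $|N_i|\leq\eta$ for a suitable constant norm. The changes of norm cost a factor independent of $\nu$. Letting $\nu\to\infty$ and then $\eta\to0$, we obtain
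\begin{equation}
\log|y(x)|-\log|y(0)|=\lambda_\nu\Re\int_\gamma\omega_i+o(\lambda_\nu).
\end{equation}
Applied to closed paths, this shows that $\Re\omega_i$ is closed. As $\omega_i$ is holomorphic, it is closed as well. Both assertions follow.
\end{proof}

\end{document}
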